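\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\bs}{\backslash}
\newcommand{\bu}{\bullet}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator*{\hocolim}{hocolim}

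\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The cohomology of quaternionic groups over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the norm one group of a quaternion division algebra over a totally real field $F$, split at no more than one real place. For every prime $\ell$ outside an explicit finite set, we compute the mod $\ell$ cohomology ring of the abstract group $G(F)$ in all degrees, and the homotopy groups of the $\ell$-localization of its classifying space. The cohomology is generated by classes of local origin, with quadratic relations given by linking numbers of primes. The main step is a form of the congruence subgroup property in all cohomological degrees, which we prove by iterating Ribet's level-lowering argument.
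\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $G$ be a simply connected simple group over a number field $F$. An old problem asks for the cohomology of the abstract group $G(F)$, and in particular for how much of it comes from the local groups $G(F_v)$. Several cases have a substantial history.

\begin{center}
\begin{tabular}{|l|l|}
\hline
degree $1$ & normal subgroups; see \cite{Mar} for quaternion algebras \\
degree $2$ & central extensions and the metaplectic kernel \cite{PR} \\
all degrees, rational coefficients & Borel--Yang \cite{BY} \\
all degrees, finite coefficients & ? \\
\hline
\end{tabular}
\end{center}

Outside the stable range of algebraic $K$-theory, little is known about the last row. Sah, quoting Lichtenbaum, singled out $H_3(\SL_2(\Q),\Z)$ as a measure of our ignorance \cite[pp.~307--308]{Sah}, and this group was determined (away from $2$) only thirty years later, by Hutchinson \cite{Hu}. His method rests on the action on the projective line, which is not available for anisotropic groups. For these, even in degree $2$, the theory of the metaplectic kernel finds the relations among the local classes without showing that they generate.

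In this paper we fill in the last row, away from finitely many primes, for norm one groups of quaternion division algebras over totally real fields with at most one split real place. These include the double covers $\mathrm{Spin}_3(F)$ of the rotation groups.

\subsection{The idea of the proof}
The group $G(F)$ is assembled from arithmetic groups by one amalgam for each prime. Its cohomology is therefore computed by large complexes of degeneracy maps between spaces of weight two modular forms. Only the Eisenstein parts of these complexes survive in the limit, and we need to show that they are highly exact. Exactness at the first step is a form of Ihara's lemma.

Ribet's proof of level lowering \cite{Ri2} plays off two reductions of a Shimura curve against each other. We do the same, keeping track of the first degree in which a suitable part of the cohomology is non-zero.
\begin{itemize}
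\item Uniformization at an inverted prime $q$ embeds the cohomology for a definite algebra in that for an indefinite algebra, in the \emph{same} degree.
\item Reduction at a prime $v$ in the level builds the cohomology for an indefinite algebra from terms of lower level and from the cohomology for a definite algebra, shifted \emph{up by one}.
\end{itemize}
Each round trip uses up one inverted prime and gains one degree. When the level can be lowered no further, there are no Eisenstein congruences at all. In $G(F)$ infinitely many primes are inverted, so we obtain vanishing in every degree.

\subsection{What is proved here?}
Let $F$ be a totally real field with ring of integers $\cO$. Let $B$ be a quaternion division algebra over $F$ which is split at $\delta \leq 1$ real places, and let $G = \SL_1(B)$. For a finite prime $v$ we write $k_v$ for the residue field and $|v|$ for its order.

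\begin{defn}
A prime $\ell$ is \emph{good} if $\ell \geq 7$, and $\ell$ divides neither the discriminant of $F$, nor the order of the finite group $K_2(\cO)$, nor $|v|(|v|^2-1)$ for any finite prime $v$ ramified in $B$.
\end{defn}

For Hamilton's quaternions over $\Q$, every $\ell \geq 7$ is good. We fix a good prime $\ell$. Call $v$ \emph{special} if $|v| \equiv \pm 1 \pmod \ell$, and \emph{generic} if $|v| \not\equiv 0, \pm 1 \pmod \ell$. Let $\cS = \cS^+ \sqcup \cS^-$ be the set of special primes, divided according to the sign.

\subsubsection{The cohomology ring}
For $w \in \cS^+$ there is a non-zero class $\xi_w \in H^1(F, \mu_\ell^{\otimes 2})$ unramified outside $w$ and $\ell$, unique up to a scalar (\S\ref{ssec: levels}). For $v \in \cS$ different from $w$, define the \emph{linking number}
\[
m_{vw} := \xi_w(\Frob_v) \in \mu_\ell^{\otimes 2} \cong \F_\ell .
\]
For a finite set $T \subset \cS$, let $R_T$ be the graded-commutative $\F_\ell$-algebra with the following presentation. For each $v \in T$ there is a generator $y_v$ of degree $3$, and a generator $x_v$ of degree $2$ if $v \in \cS^+$ and of degree $4$ if $v \in \cS^-$. The relations are
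\[
x_v^2 = x_v y_v = 0, \qquad x_v \sum_{w} m_{vw} y_w = y_v \sum_{w} m_{vw} y_w = 0 \qquad (v \in T),
\]
where $w$ runs over the elements of $T \cap \cS^+$ other than $v$. If $\delta = 1$ there is one more generator $\varepsilon$, of degree $2$, with $\varepsilon^2 = 0$. For $T \subset T'$, setting the extra generators to zero defines a map $R_{T'} \to R_T$.

\begin{thm}\label{thm: ring}
There is an isomorphism of graded rings $H^*(G(F), \F_\ell) \cong \varprojlim_T R_T$. The classes $x_v, y_v$ come from the continuous cohomology of $G(F_v)$, and $\varepsilon$ is the Euler class at the split real place.
\end{thm}

\subsubsection{The homotopy groups}
Let $L$ denote localization with respect to $\Z_{(\ell)}$-homology \cite{Bo}. For a perfect group $\Gamma$ the space $LB\Gamma$ is the $\ell$-local plus construction, so the homotopy groups of $LBG(F)$ are unstable $K$-groups. Let $D$ be a point if $\delta = 0$, and the $\ell$-local $2$-sphere if $\delta = 1$. For $v \in \cS$ put $E_v := LB\SL_2(k_v)$, let $\Delta_v$ be the $\ell$-Sylow subgroup of the diagonal torus of $\SL_2(k_v)$, and let $\Phi_v$ be the homotopy fiber of $B\Delta_v \to E_v$.

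\begin{thm}\label{thm: homotopy}
The space $LBG(F)$ is simply connected, and for all $i \geq 2$
\[
\pi_i (LBG(F)) \cong \pi_i (D) \oplus \bigoplus_{v \in \cS} \pi_i (S^1 \wedge \Phi_v).
\]
\end{thm}

For example, the case $i=2$ gives the Schur multiplier: $H_2(G(F), \Z_{(\ell)}) \cong \Z_{(\ell)}^{\delta} \oplus \bigoplus_v k_v^\times \otimes \Z_{(\ell)}$.

\subsubsection{Congruence subgroups}
Both theorems are deduced from the following one. Parahoric levels are defined in \S\ref{ssec: levels}.

\begin{thm}\label{thm: csp}
Let $\Sigma$ be a set of finite primes containing all but finitely many generic primes, let $K$ be a parahoric level, and let $\Gamma = G(F) \cap \prod_{v \notin \Sigma} K_v$. Let $\p \notin \Sigma$ be a prime not dividing $\ell$ with $K_\p = \SL_2(\cO_\p)$, and let $\Gamma(\p)$ be the kernel of $\Gamma \to \SL_2(k_\p)$. Then $\SL_2(k_\p)$ acts trivially on $H^i(\Gamma(\p), \F_\ell)$ for every $i$.
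\end{thm}

In degree $1$ this is the sort of statement that follows from centrality of the congruence kernel; see \cite{Ra} for centrality when $\Sigma$ has positive density. In higher degrees, the closest results that we know are those of Calegari--Emerton \cite{CE} and Calegari \cite{Cal}. They concern $\SL_N$ with $N$ large compared to the degree, whereas here the group is fixed and the degree is arbitrary.

\begin{remark}
We prove nothing at the finitely many primes which are not good, nor for algebras split at two or more real places. The hypothesis on $K_2(\cO)$ is essential to our method, because it supplies the base of the induction (Lemma \ref{lem: base}).
\end{remark}

\subsection{Guide to the paper}
In \S\ref{sec: curves} we collect what we need about modular forms and Shimura curves. The induction described above is carried out in \S\ref{sec: switch}. It gives the trivial action at one generic prime, and \S\ref{sec: csp} transfers this to all primes, proving Theorem \ref{thm: csp}. We prove Theorem \ref{thm: homotopy} in \S\ref{sec: homotopy} and Theorem \ref{thm: ring} in \S\ref{sec: ring}. A lemma on towers of modules is left to Appendix \ref{app}.

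\section{Shimura curves and their reductions}\label{sec: curves}

In \S\S\ref{sec: curves}--\ref{sec: csp} the algebra has to vary. There $B$ denotes any quaternion division algebra over $F$ which is split at the primes above $\ell$, and at either no real place (\emph{definite}) or exactly one (\emph{indefinite}). Coefficients are in $\Lambda := \ol{\F}_\ell$ unless indicated.

\subsection{Levels}\label{ssec: levels}
Let $\omega$ be the mod $\ell$ cyclotomic character. It has order $\ell - 1$, even on the inertia group of a prime above $\ell$. By Tate's theorem $H^2(\cO[1/\ell], \omega^2) = K_2(\cO)/\ell$. Since $\omega^2$ is totally even, the Euler characteristic formula then gives
\begin{equation}\label{eq: regular}
H^1(\cO[1/\ell], \omega^2) = H^2(\cO[1/\ell], \omega^2) = 0 .
\end{equation}
Hence the residue map $H^1(F, \omega^2) \to \bigoplus_{w \in \cS^+} \F_\ell$ is an isomorphism. This produces the classes $\xi_w$ and shows that they form a basis.

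If $B$ is split at $v$, let $K_v^0 = \SL_2(\cO_v)$, let $K_v^1$ be its conjugate by $\mathrm{diag}(1, \varpi_v)$, and let $I_v = K_v^0 \cap K_v^1$. Let $K(v)$ be the kernel of $K_v^0 \to \SL_2(k_v)$. A compact open subgroup $K = \prod K_v$ of $G(\A_f)$ is \emph{parahoric} if $K_v \in \{K_v^0, K_v^1, I_v\}$ at split primes and $K_v = G(F_v)$ at ramified primes.

\begin{defn}
A prime $v$ is \emph{bad} for $(B,K)$ if it is special, and either $B$ is ramified at $v$ or $K_v = I_v$.
\end{defn}

If $B$ is definite, let $\M(K)$ be the space of $\Lambda$-valued functions on $G(F) \bs G(\A_f)/K$. If $B$ is indefinite, let $X(K)$ be the quotient of the upper half plane by $G(F) \cap K$, a connected proper curve, and let $\M(K) = H^1(X(K))$. We regard these quotients as stacks. The stabilizers have order prime to $\ell$ because $[F(\mu_\ell):F] > 2$, so this does not affect cohomology.

\subsection{Inverting primes}\label{ssec: diagrams}
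For a set $\Sigma$ of finite primes put $\Gamma_\Sigma(K) := G(F) \cap \prod_{v \notin \Sigma} K_v$. Let $Q$ be a finite set of split primes. Letting $K_q$ run through $K_q^0 \supset I_q \subset K_q^1$ for each $q \in Q$, we obtain a diagram of $3^{\# Q}$ levels. If $V$ is a contravariant functor of the level, we write $H^i(Q, V)$ for the derived limits of $V$ over this diagram. They are computed by the complex in degrees $0, \ldots, \#Q$ which in the direction of each $q$ is $V(K_q^0) \oplus V(K_q^1) \to V(I_q)$.

Suppose that $Q$ is non-empty. Strong approximation and the action on a product of trees give
\[
H^i(\Gamma_Q(K)) = H^i(Q, \M) \quad (B \text{ definite}), \qquad H^i(\Gamma_Q(K)) = H^i(X_\bu) \quad (B \text{ indefinite}),
\]
where $X_\bu$ is the corresponding diagram of curves and finite \'etale maps. There is a spectral sequence $H^i(Q, H^j(X)) \Rightarrow H^{i+j}(X_\bu)$. This link between degeneracy maps and $S$-arithmetic groups is used in \cite{CV} to study level raising.

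\subsection{Hecke operators}
For $r$ outside a finite set containing all the primes in play, let $t_r$ be the Hecke operator attached to $\mathrm{diag}(\varpi_r, \varpi_r^{-1})$. Let $\n$ be the ideal generated by the elements $t_r - |r|^2 - |r|$. It annihilates the constant functions, and $H^0$ and $H^2$ of the curves.

The version of $\M(K)$ with coefficients in $\ol{\Z}_\ell$ is free and reduces to $\M(K)$. By Jacquet--Langlands, its eigenforms other than the constants come from cuspidal Hilbert modular representations $\pi$ of parallel weight two. Such a $\pi$ has an irreducible Galois representation $\rho$, which satisfies local-global compatibility at all primes \cite{Ca2, Ta, Sk}, and $t_r$ acts by $|r| \tr \ad^0\rho(\Frob_r) - 1$. So $\pi$ contributes to the localization at $\n$ exactly when
\begin{equation}\label{eq: eis}
(\ad^0 \ol\rho)^{\mathrm{ss}} = 1 \oplus \omega \oplus \omega^{-1}.
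\end{equation}
In particular, the localization does not depend on the finite set of omitted primes.

The next lemma follows a familiar argument of Ribet \cite{Ri1} and Mazur \cite{Maz}.

\begin{lemma}\label{lem: base}
Suppose $K$ is parahoric and $(B,K)$ has no bad primes. Then $\M(K)_\n$ consists of the constants if $B$ is definite, and is zero if $B$ is indefinite.
\end{lemma}

\begin{proof}
Suppose that some $\pi$ contributes. By \eqref{eq: eis} the projective image of $\ol\rho$ is an extension of a cyclic group by an $\ell$-group, so $\ol\rho$ is reducible, and $\ol\rho^{\mathrm{ss}} = \chi \oplus \chi\omega$ for some $\chi$. By Ribet's lemma there is a lattice whose reduction is a non-split extension with sub $\chi$ and quotient $\chi\omega$. Let $\eta \in H^1(F, \omega^{-1})$ be its class. At a special prime $\rho$ is projectively unramified, so $\eta$ is unramified. At a generic prime $v$ we have $H^1(F_v, \omega^{-1}) = 0$.

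Let $v \mid \ell$. After a local twist, $\pi_v$ is unramified or Steinberg. In the first case the reduction is finite flat. By Raynaud's classification, its sub and quotient restrict to inertia as $\prod \omega_j^{a_j}$ and $\prod \omega_j^{1-a_j}$, where the $\omega_j$ are the fundamental characters and $a_j \in \{0,1\}$. Their ratio is $\omega = \prod \omega_j$, which forces all $a_j = 0$. So the sub is \'etale and the quotient is multiplicative, and the connected-\'etale sequence splits the extension. In the second case the inertial characters are $1$ and $\omega$, and the lattice has a stable line on which inertia acts by the cyclotomic character. As $\omega^2$ is ramified, it is the quotient which has inertial character $\omega$, so this line splits the extension.

Thus $\eta$ lies in the subgroup of $H^1(\cO[1/\ell], \omega^{-1})$ of classes trivial above $\ell$. By Poitou--Tate duality and \eqref{eq: regular}, this subgroup is zero, a contradiction.
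\end{proof}

\begin{lemma}\label{lem: types}
Suppose $\pi$ satisfies \eqref{eq: eis}, and let $v \nmid \ell$.
\begin{enumerate}
\item The diagonal torus of $\SL_2(k_v)$ acts through an $\ell$-group on the vectors of $\pi_v$ fixed by the pro-unipotent radical of $I_v$.
\item If $\pi_v$ is a discrete series, the norm one group of the local division algebra acts through an $\ell$-group on its Jacquet--Langlands transfer.
\end{enumerate}
\end{lemma}

\begin{proof}
Inertia at $v$ acts on $\ad^0\rho$ through a pro-$\ell$ group. So up to twist $\pi_v$ is either Steinberg, or is attached to a pair of tame inertial characters whose ratio has $\ell$-power order. Both claims now follow from the explicit form of the correspondences in depth zero \cite{BH}.
\end{proof}

\begin{lemma}\label{lem: eis}
Let $K$ be any level, let $\Sigma$ contain all but finitely many generic primes, and let $Q \subset \Sigma$ be a non-empty finite set of split primes. Then the image of $H^*(\Gamma_\Sigma(K)) \to H^*(\Gamma_Q(K))$ lies in the summand $H^*(\Gamma_Q(K))_\n$.
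\end{lemma}

\begin{proof}
For $r \in \Sigma$, the operator $t_r$ acts on the image by its degree, because it is defined by a conjugation which is inner in $\Gamma_\Sigma(K)$. So it suffices to prove \eqref{eq: eis} for any $\ol\rho$ with $t_r = |r|^2 + |r|$ for almost all generic $r$. By Chebotarev's theorem, the Brauer character of the virtual representation $z = [\ad^0\ol\rho] - [1] - [\omega] - [\omega^{-1}]$ vanishes wherever $\omega^2 \neq 1$. Hence $z \otimes \omega^2 = z$, and the multiplicities of $1, \omega, \omega^{-1}$ in $z$ equal those of $\omega^2, \omega^3, \omega^{-3}$. As $\ell \geq 7$, none of the last three characters is among the first three, so these multiplicities are non-negative. Thus $\ad^0\ol\rho$ has $1$, $\omega$ and $\omega^{-1}$ as constituents.
\end{proof}

\subsection{Four reductions}\label{ssec: geometry}
Let $B$ be indefinite and $v \nmid \ell$. Let $\ol{B}$ be the definite algebra obtained by changing the invariants at $v$ and at the split real place. We write $\ol{G}$ and $\ol{\M}$ for the corresponding objects, and identify $\ol{G}(\A_f^v)$ with $G(\A_f^v)$. We use the following known descriptions of $X(K)$ over the completed maximal unramified extension of $F_v$. \emph{All of them are equivariant for $G(\A_f^v)$}, so they apply to the diagrams of \S\ref{ssec: diagrams} when $v \notin Q$, and respect the Hecke operators.

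The references treat the curves attached to $B^\times$, of which ours are geometric components \cite[\S 4]{Ca1}. When $F = \Q$ the curves parametrize abelian surfaces and the same statements are obtained more directly; see \cite{BC, Bu}.

\subsubsection{Ramified primes}\label{sssec: CD}
If $B$ is ramified at $v$ and $K_v = G(F_v)$, then $X(K)$ is isomorphic to the Mumford curve $\ol{G}(F) \bs (\mathcal{H}_v \times G(\A_f^v))/K^v$, where $\mathcal{H}_v$ is Drinfeld's half plane \cite{BC, Va}. Its dual graph is the corresponding quotient of the tree. Writing $W$ for $H^1$ of this graph, and indicating only the level at $v$, we get exact sequences
\begin{gather}
0 \to \Lambda \to \ol\M(K_v^0) \oplus \ol\M(K_v^1) \to \ol\M(I_v) \to W \to 0, \label{eq: CD1} \\
0 \to W \to \M(K) \to \ol\M(I_v)(-1) \to \big(\ol\M(K_v^0) \oplus \ol\M(K_v^1)\big)(-1) \to \Lambda(-1) \to 0. \label{eq: CD2}
\end{gather}
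The Mumford curve is defined over $F_v$. For this structure the Galois group acts trivially on the graph, and by the indicated twists on the other terms.

\subsubsection{Good reduction}\label{sssec: good}
If $K_v = K_v^0$, then $X(K)$ has a smooth model \cite{Ca1}. Its special fiber has a non-empty finite set $Z$ of supersingular points, and $H^0(Z) = \ol\M$, with level $\ol{G}(F_v)$ at $v$ \cite[\S 11]{Ca1}. The ordinary locus $X^\circ$ carries the Igusa cover $\Ig^\circ \to X^\circ$, a $k_v^\times$-torsor which is totally ramified along $Z$ and therefore connected. The Kodaira--Spencer isomorphism identifies the canonical bundle $\Omega$ with the square of the Hodge bundle of Carayol's divisible $\cO_v$-module. The Hasse invariant is a section of the $(|v|-1)$-st power of the Hodge bundle with divisor $Z$, and the Hodge bundle is canonically trivial on the Igusa cover (see \cite{Ka}). So on the special fiber
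\begin{equation}\label{eq: hasse}
\Omega^{\otimes (|v|-1)} \cong \cO_X(2Z), \qquad \Omega|_{\Ig^\circ} \cong \cO_{\Ig^\circ}.
\end{equation}

\subsubsection{Iwahori level}\label{sssec: DR}
If $K_v = I_v$, then $X(K)$ has a semistable model. Its special fiber is the union of the special fibers at levels $K_v^0$ and $K_v^1$, crossing along $Z$ \cite{Ca1, Ja}. The projection to level $K_v^0$ is an isomorphism on one component and purely inseparable on the other. By \cite[\S 11]{Ca1}, the square of Frobenius acts on supersingular points as a central element does. Dividing by that element gives a semilinear automorphism $\varphi$ of the models at levels $I_v$ and $K_v^0$ which acts trivially on $Z$. It acts by $|v|^2$ on $\Lambda(-1)$.

\subsubsection{Full level}\label{sssec: full}
If $K_v = K(v)$, then $X(K)$ has a regular model over the tame extension with uniformizer $\varpi'$, where $(\varpi')^{|v|-1} = -\varpi_v$ \cite[\S\S 7--9]{Ca1}. Its supersingular points map bijectively to $Z$, and it is smooth elsewhere. The special fiber has $|v|+1$ components, each an Igusa curve up to a purely inseparable map. The upper unipotent subgroup $U \subset \SL_2(k_v)$ acts trivially on one component, and permutes the others simply transitively.

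At a supersingular point, the Drinfeld basis gives regular parameters $s,t$. The group $U$ fixes $s$ and fixes $t$ modulo $s$, and $\varpi'$ is a unit times $s \prod_{u \in U} u(t)$. By \cite[7.5.2]{KM}, the elements $s$ and $\prod_u u(t)$ are regular parameters on $X(K)/U$. So this quotient has an ordinary double point at each supersingular point.

Finally, the sum of the stalks of $R^1\Psi\Lambda$ at the supersingular points is the space $\ol\M(\tau)$ of automorphic forms for $\ol{G}$ with values in a finite-dimensional smooth representation $\tau$ of $\ol{G}(F_v)$, which carries a commuting action of $\SL_2(k_v)$ \cite{Ca2}.

\section{Level lowering in all degrees}\label{sec: switch}

\subsection{The new part at a generic prime}
Fix a generic prime $q_0$, and consider only pairs $(B,K)$ with $K_{q_0} = K_{q_0}^0$. Let $K'$ be obtained from $K$ by putting $I_{q_0}$ at $q_0$. For each of the spaces $V$ above, define
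\[
V^\natural(K) := \coker\big(V(K) \to V(K')\big)_\n .
\]
The map $V(K) \to V(K')$ is injective, because the index $|q_0|+1$ is invertible. So $\natural$ preserves all our exact sequences. It kills the constants, and $H^0$ and $H^2$ of connected curves.

\begin{thm}\label{thm: switch}
Let $K$ be a parahoric level such that $(B,K)$ has at most $n$ bad primes. Let $Q$ be a finite set of generic primes, split in $B$ and different from $q_0$. Then
\[
H^i(Q, \M^\natural) = 0 \quad \text{for } i < \#Q - n.
\]
\end{thm}

\subsection{Proof of Theorem \ref{thm: switch}}
If there are no bad primes then $\M^\natural = 0$ by Lemma \ref{lem: base}. If $Q$ is empty there is nothing to prove. We induct on $n + \#Q$, and for given $n$ and $\#Q$ we treat the definite algebras first.

\subsubsection{Definite algebras}\label{sssec: qstep}
Choose $q \in Q$, and view the given algebra as the $\ol{B}$ of an indefinite algebra $B$ ramified at $q$. Since $q$ is generic, this creates no new bad prime. By \eqref{eq: CD1},
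\[
H^i(Q, \ol\M^\natural) = H^{i-1}(Q - \{q\}, W^\natural).
\]
By \eqref{eq: CD2}, a Frobenius element acts by $1$ on $W$ and by $|q| \neq 1$ on $\M/W$. So the diagram $W^\natural$ is a direct summand of the diagram $\M^\natural$. By induction, the right side vanishes for $i - 1 < \#Q - 1 - n$.

\subsubsection{Indefinite algebras ramified at a bad prime}
Let $v$ be such a prime, and put $N = \ol\M^\natural(K_v^0) \oplus \ol\M^\natural(K_v^1)$. By \eqref{eq: CD1} and \eqref{eq: CD2}, the diagram $\M^\natural$ is an extension of the kernel of a surjection $\ol\M^\natural(I_v) \to N$ by the cokernel of an injection $N \to \ol\M^\natural(I_v)$. By the definite case, $H^i(Q, \ol\M^\natural(I_v)) = 0$ for $i < \#Q - n$. The levels in $N$ have at most $n-1$ bad primes, so $H^i(Q,N) = 0$ for $i < \#Q - n + 1$. The long exact sequences give the claim.

\subsubsection{Indefinite algebras with Iwahori level at a bad prime}
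Let $v$ be such a prime. By \S\ref{sssec: DR}, the diagram $\M^\natural$ has a filtration with graded pieces
\[
\ol\M^\natural, \qquad \M^\natural(K_v^0) \oplus \M^\natural(K_v^1), \qquad \ol\M^\natural(-1).
\]
The outer pieces belong to a definite algebra with at most $n$ bad primes. The middle piece has at most $n-1$. This finishes the induction. \qed

\section{The action of congruence quotients}\label{sec: csp}

Let $\p \nmid \ell$ be split in $B$. Let $K$ be a level with $K_\p = K(\p)$ which is parahoric elsewhere, with $n$ bad primes other than $\p$. Let $Q$ be a finite set of split generic primes different from $\p$, and choose $q_0$ outside $Q \cup \{\p\}$. Fix a non-trivial character $\psi \colon U \to \Lambda^\times$. A subscript $\psi$ denotes the $\psi$-isotypic summand. It kills the constants, and $H^0$ and $H^2$ of $X(K)$.

\begin{prop}\label{prop: whittaker}
We have $H^i(\Gamma_Q(K))_{\psi, \n} = 0$ for $i < \#Q - n - 3$.
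\end{prop}

Until \S\ref{ssec: end csp} we take $B$ indefinite. Let $\gamma \in H^2(X_\bu)$ be the first Chern class of the canonical bundle. We will study multiplication by $\gamma$ twice, by reduction at $\p$ and by reduction at $q_0$.

\subsection{Reduction at $\p$}
Use \S\ref{sssec: full} with $v = \p$. The special fiber of $X(K)/U$ has two components. Let $\iota \colon C \to X(K)/U$ be the image of the components which $U$ permutes freely, and let $j \colon C^\circ \to C$ be its ordinary locus. Let $\mathcal{F}$ be the $\psi$-part of the pushforward of $R\Psi\Lambda$ to $X(K)/U$.

At an ordinary point of the other component the stalk of $\mathcal{F}$ is zero, because the point has a single preimage, which is smooth. So $\mathcal{F}$ is supported on $C$. Similarly $\mathcal{H}^0(\mathcal{F}) = j_!\Lambda$, because $U$ fixes the supersingular points.

\begin{lemma}\label{lem: gamma}
Multiplication by $\gamma$ is zero on $H^*(X_\bu)_\psi$.
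\end{lemma}

\begin{proof}
The complex $\mathcal{F}$ computes $H^*(X_\bu)_\psi$, and it is a module over the nearby cycles $\mathcal{N} = R\Psi\Lambda$ of $X_\bu/U$. Since $\mathcal{F}$ is supported on $C_\bu$, the action of $\gamma$ depends only on its image in $H^2(C_\bu, \iota^*\mathcal{N})$.

The natural map $\iota^*\mathcal{N} \to Rj_*\Lambda$ is an isomorphism. Indeed, at a double point both sides have stalk $\Lambda$ in degree $0$, and in degree $1$ both are spanned by the Kummer class of the parameter $s$. So $H^2(C_\bu, \iota^*\mathcal{N}) = H^2(C_\bu^\circ)$. The canonical bundle of the generic fiber is pulled back from level $K_\p^0$, so the image of $\gamma$ in this group is the Chern class of the pullback of $\Omega$ to the Igusa curve. It vanishes by \eqref{eq: hasse}.
\end{proof}

\begin{lemma}\label{lem: full}
We have $H^i(Q, \M^\natural_\psi) = 0$ for $i < \#Q - n - 1$.
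\end{lemma}

\begin{proof}
Write $\ol\M^\natural$ and $\M^\natural(K_\p^0)$ for the diagrams with maximal level at $\p$. They are parahoric with at most $n+1$ bad primes. By Theorem \ref{thm: switch} it suffices to show that $\M^\natural_\psi$ is an iterated extension of copies of these two.

Since $\Ig^\circ$ is connected at every level, $\natural$ kills its $H^2_c$. The two cohomology sheaves of $\mathcal{F}$ therefore give an exact sequence
\[
0 \to H^1_c(\Ig^\circ)^\natural \to \M^\natural_\psi \to \ol\M(\tau_\psi)^\natural \to 0.
\]
By Lemma \ref{lem: types}(2), we have $\ol\M(\sigma)_\n = 0$ for every non-trivial irreducible representation $\sigma$ of $\ol{G}(F_\p)$ over $\Lambda$. So the last term is an iterated extension of copies of $\ol\M^\natural$.

Decompose the first term under the prime-to-$\ell$ part of $k_\p^\times$. For a non-trivial character, the summand of $H^1_c(\Ig^\circ)$ agrees with the summand of $H^1$ of the complete Igusa curve, by total ramification. This is a subquotient of $H^1(X(K)/U)$, so its localization at $\n$ vanishes by Lemma \ref{lem: types}(1). The remaining summand is $H^1_c(X^\circ, \Lambda[\Delta])$, where $\Delta$ is the $\ell$-part of $k_\p^\times$. Filter $\Lambda[\Delta]$ by submodules with trivial quotients. For each submodule $H^0_c$ is zero and $H^2_c$ is killed by $\natural$. So $H^1_c(\Ig^\circ)^\natural$ is an iterated extension of copies of $H^1_c(X^\circ)^\natural$, which is an extension of $\M^\natural(K_\p^0)$ by $\ol\M^\natural$.
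\end{proof}

\subsection{Reduction at $q_0$}\label{ssec: q0}
Now use \S\S\ref{sssec: good}--\ref{sssec: DR} with $v = q_0$. Thus $Z_\bu$ and $X_\bu^\circ$ now denote the supersingular and ordinary loci modulo $q_0$. In this subsection \emph{all cohomology groups are replaced by their $(\psi, \n)$-parts}. Put $N = \#Q - n - 1$.

Push forward the nearby cycles at level $K'$ to the special fiber at level $K$, and take the cone of the map from $\Lambda$. The resulting complex $\mathcal{K}$ computes the cokernel of $H^*(X_\bu(K)) \to H^*(X_\bu(K'))$. By Lemma \ref{lem: full}, $H^i(\mathcal{K}) = H^{i-1}(Q, \M_\psi^\natural)$ vanishes for $i \leq N$. By \S\ref{sssec: DR}, the sheaf $\mathcal{H}^0(\mathcal{K})$ is the extension by zero of $\Lambda$ from $X^\circ$, and $\mathcal{H}^1(\mathcal{K}) = \Lambda_Z(-1)$. So the boundary map
\[
\partial \colon H^{i-2}(Z_\bu)(-1) \to H^i(X_\bu, Z_\bu)
\]
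is an isomorphism for $i \leq N$.

In this range $\varphi$ acts on $H^i(X_\bu, Z_\bu)$ by $|q_0|^2 \neq 1$, while it acts trivially on $H^{i-1}(Z_\bu)$. So the connecting map between them is zero. We draw three conclusions for $i \leq N$.
\begin{enumerate}
\item Restriction $H^{i-1}(X_\bu) \to H^{i-1}(Z_\bu)$ is surjective.
\item The composite $H^{i-2}(Z_\bu)(-1) \xrightarrow{\partial} H^i(X_\bu, Z_\bu) \to H^i(X_\bu)$ is injective.
\item The Gysin map $H^{i-2}(Z_\bu)(-1) \to H^i(X_\bu)$ is zero. Indeed, by \eqref{eq: hasse} its composite with the surjective restriction map is a multiple of $\gamma$, and Lemma \ref{lem: gamma} applies.
\end{enumerate}
The composite in (2) is induced by a map to $\Lambda$ from a complex supported on $Z_\bu$. Its image therefore dies on $X^\circ_\bu$, and so lies in the image of the Gysin map. By (2) and (3), both $H^{i-2}(Z_\bu)$ and $H^i(X_\bu, Z_\bu)$ vanish for $i \leq N$. Hence
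\begin{equation}\label{eq: indef}
H^i(X_\bu)_{\psi, \n} = 0 \quad \text{for } i < \#Q - n - 2.
\end{equation}

\subsection{Final steps}\label{ssec: end csp}

\begin{proof}[Proof of Proposition \ref{prop: whittaker}]
The indefinite case is \eqref{eq: indef}. For a definite algebra, the argument of \S\ref{sssec: qstep} applies with the $(\psi,\n)$-part in place of $\natural$. It exhibits the group in question as a summand of $H^i(X_\bu)_{\psi,\n}$ for a diagram of curves indexed by $Q - \{q\}$, and we apply \eqref{eq: indef} again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: csp}]
Replace $K_\p$ by $K(\p)$, so that $\Gamma(\p) = \Gamma_\Sigma(K)$. Fix $i$ and a finite set $Q_1 \subset \Sigma$ of split primes. Choose a set $Q \subset \Sigma - Q_1$ of split generic primes so large that Proposition \ref{prop: whittaker} applies in degrees $\leq i$ to every level in the diagram of $Q_1$. The spectral sequence of that diagram gives $H^i(\Gamma_{Q_1 \cup Q}(K))_{\psi,\n} = 0$.

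The group $H^i(\Gamma(\p))$ is the inverse limit of the finite-dimensional spaces $H^i(\Gamma_{Q_1 \cup Q}(K))$. By Lemma \ref{lem: eis} its $\psi$-part is zero. As $\psi$ was any non-trivial character, $U$ acts trivially. The conjugates of $U$ generate $\SL_2(k_\p)$.
\end{proof}

\section{The homotopy type}\label{sec: homotopy}

We return to the algebra $B$ of the introduction, which is split at all special primes. As in \cite{Cal}, triviality of the action lets us localize a fibration of classifying spaces. The resulting comparison with local spaces is in the spirit of the models of Dwyer--Friedlander \cite{DF}.

\subsection{The local spaces}\label{ssec: local}
Let $v \in \cS$. Both $K_v^0$ and $K_v^1$ surject onto $\SL_2(k_v)$. Let $\ol{I}_v$ be the image of $I_v$ in the product of the two quotients. Then $LB\ol{I}_v \simeq B\Delta_v$, and we define
\[
A_v := \hocolim (E_v \leftarrow LB\ol{I}_v \rightarrow E_v).
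\]
Its mod $\ell$ cohomology is the continuous cohomology of $\SL_2(F_v)$. We view $E_v$ as a subspace of $A_v$ by means of $K_v^0$.

The two maps $B\Delta_v \to E_v$ agree, so there is a \emph{folding} retraction $A_v \to E_v$. Its fiber is the suspension of $\Phi_v$, and hence
\begin{equation}\label{eq: fold}
\pi_i(A_v, E_v) \cong \pi_i(S^1 \wedge \Phi_v).
\end{equation}
The space $E_v$ is $2$-connected with finite homotopy groups, since $\SL_2(k_v)$ is perfect with cyclic $\ell$-Sylow subgroup. For a finite set $T \subset \cS$, put $A_T = \prod_{v \in T} A_v$ and $E_T = \prod_{v \in T} E_v$.

\subsection{A cartesian square}
Let $\Sigma_0$ be the set of all non-special finite primes, and let $K^0$ be the parahoric level which is $K_v^0$ at every split prime. Put
\[
Y_T := LB\Gamma_{\Sigma_0 \cup T}(K^0).
\]

\begin{lemma}\label{lem: bottom}
For every parahoric $K$, the group $\Gamma_{\Sigma_0}(K)$ has the rational cohomology of $D$, compatibly with change of level. Moreover $Y_\emptyset \simeq D$, and if $\delta = 1$ the Euler class $\varepsilon$ generates $H^2(Y_\emptyset, \F_\ell)$.
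\end{lemma}

\begin{proof}
No cusp form has $t_r = |r|^2 + |r|$ in characteristic zero, because its local components are generic. So by the first sentence of the proof of Lemma \ref{lem: eis}, only the constants, or $H^0$ and $H^2$ of the curves, contribute to the rational cohomology. These form constant diagrams, which gives the first claim.

For $K = K^0$ the same holds mod $\ell$ by Lemmas \ref{lem: base} and \ref{lem: eis}. Here we use that the degrees $|v|+1$ are invertible for $v \in \Sigma_0$. So $Y_\emptyset$ has the $\Z_{(\ell)}$-homology of $D$. It is therefore simply connected, and equivalent to $D$.

If $\delta = 1$, then $\pm 2\varepsilon$ restricts to the canonical class of $X(K^0)$. Up to sign and a power of $2$, this has degree $\zeta_F(-1) \prod (|v|-1)$, the product being over the finite primes ramified in $B$. This is an $\ell$-adic unit by the odd part of the Birch--Tate conjecture, proved in \cite{Wi}.
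\end{proof}

\begin{prop}\label{prop: square}
The space $Y_T$ is simply connected, and the following square is homotopy cartesian.
\[
\begin{tikzcd}
Y_\emptyset \ar[r] \ar[d] & Y_T \ar[d] \\
E_T \ar[r] & A_T
\end{tikzcd}
\]
\end{prop}

\begin{proof}
Let $K$ run through the diagram of levels attached to $T$. Put $Y(K) = LB\Gamma_{\Sigma_0}(K)$, and let $E(K)$ be the product over $v \in T$ of $E_v$ or $LB\ol{I}_v$, according as $K_v$ is maximal or Iwahori. We claim that the map of diagrams $Y(K) \to E(K)$ is cartesian.

It is enough to treat an inclusion $K_1 \subset K$ of levels differing at one prime $v$. Write $\Gamma = \Gamma_{\Sigma_0}(K)$ and $H = \SL_2(k_v)$, and let $P \subset H$ be the image of $I_v$, a Borel subgroup. Consider the maps
\[
B\Gamma(v) \to Y(K) \times_{E_v} \ast, \qquad B\Gamma_{\Sigma_0}(K_1) \to Y(K) \times_{E_v} BP, \qquad B\Gamma \to Y(K) \times_{E_v} BH.
\]
The second and third are the homotopy orbits of the first under $P$ and $H$. Since $E_v$ is simply connected, replacing $BP$ and $BH$ by their localizations does not change the $\Z_{(\ell)}$-homology of the targets. So the third map is a homology equivalence.

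The group $H$ acts trivially on the mod $\ell$ homology of the target of the first map, and also on that of its source, by Theorem \ref{thm: csp}. If the first map were not a mod $\ell$ equivalence, the lowest non-zero homology group of its cone would have non-zero $H$-coinvariants, and the third map would not be one either. So the first map, and hence the second, is a mod $\ell$ equivalence. The second is also a rational equivalence, by Lemma \ref{lem: bottom} and because $\Phi_v$ is rationally acyclic. Finally $Y(K) \times_{E_v} LB\ol{I}_v$ is local, being a limit of local spaces. It is therefore $Y(K_1)$, which proves the claim.

By Puppe's theorem \cite{Pu}, the square in the statement is cartesian with $\hocolim Y(K)$ in place of $Y_T$. Its vertical fiber is $D \times \Omega E_T$, as $E_T$ is $2$-connected. This fiber and $A_T$ are simply connected and local, so the same is true of $\hocolim Y(K)$. It receives a homology equivalence from $\hocolim B\Gamma_{\Sigma_0}(K) = B\Gamma_{\Sigma_0 \cup T}(K^0)$, so it is $Y_T$.
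\end{proof}

\subsection{Splitting off the sphere}
Put $Y = LBG(F) = \hocolim_T Y_T$. The next argument is that of Deligne--Sullivan \cite{DS}.

\begin{lemma}\label{lem: null}
If $\delta = 1$, the Euler class $Y \to B\mathrm{SO}(2)^\wedge_\ell$ lifts to $(S^2)^\wedge_\ell$. In particular $\varepsilon^2 = 0$ in $H^4(Y, \F_\ell)$.
\end{lemma}

\begin{proof}
As $S^2$ is the fiber of $B\mathrm{SO}(2) \to B\mathrm{SU}(2)$, we must show that $BG(F) \to B\mathrm{SU}(2)^\wedge_\ell$ is null-homotopic. This can be tested on finite subcomplexes \cite{Su}, hence on finitely generated subgroups. Such a subgroup lies in $\SL_2(\cO_q)$ for some generic $q$. Embed the strict henselization of $\cO_q$ in $\CC$, extending the split real place. The comparison of the \'etale homotopy types of $B\SL_2$ in the two characteristics \cite[\S 8]{Fr} shows that the map factors through $B\SL_2(k_q)$. This group has order prime to $\ell$.
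\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: homotopy}]
By Proposition \ref{prop: square} and \eqref{eq: fold}, we have $\pi_i(Y, D) \cong \bigoplus_{v \in \cS} \pi_i(S^1 \wedge \Phi_v)$, a torsion group. This settles the case $\delta = 0$.

If $\delta = 1$, the composite $D \to Y \to (S^2)^\wedge_\ell$ is an $\ell$-completion, by Lemma \ref{lem: bottom}. So $\pi_i(D) \to \pi_i(Y)$ is injective with torsion cokernel. The quotient of $\pi_i(D) \otimes \Z_\ell$ by $\pi_i(D)$ is torsion-free, so $\pi_i(Y)$ and $\pi_i(D)$ have the same image in $\pi_i((S^2)^\wedge_\ell)$. This splits the injection.
\end{proof}

\section{The cohomology ring}\label{sec: ring}

In this section coefficients are in $\F_\ell$ unless indicated.

\subsection{Local classes}\label{ssec: local classes}
For $v \in \cS$, the ring $H^*(E_v)$ is free graded-commutative on classes $e_v$ and $c_v$ of degrees $3$ and $4$. We pull them back to $A_v$ by folding. The Mayer--Vietoris sequence shows that $H^*(A_v)$ is free over $\F_\ell[c_v]$ on classes $1, e_v, x_v, y_v$, of which the last two vanish on $E_v$.
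\begin{itemize}
\item If $v \in \cS^+$, let $a, b$ be generators of $H^*(\Delta_v)$ in degrees $1$ and $2$. Then $H^*(E_v)$ is the subring generated by $ab$ and $b^2$. We let $x_v$ and $y_v$ be the coboundaries of $a$ and $b$.
\item If $v \in \cS^-$, then $A_v = E_v \vee E_v$. We let $x_v$ and $y_v$ be the generators of degrees $4$ and $3$ of the second summand.
\end{itemize}
In both cases, every product of two of $e_v, x_v, y_v$ is divisible by $c_v$.

The group $\GL_2(F_v)$ acts on continuous cohomology through a finite $2$-group. Its subgroup $\GL_2(\cO_v)$ acts trivially on the homology of $E_v$, and the Atkin--Lehner element exchanges the two copies of $E_v$ and inverts $\Delta_v$. It follows that $e_v$, the folding map $H_3(A_v, \Z) \to H_3(E_v, \Z)$, and $y_v$ for $v \in \cS^+$ are all invariant.

\subsection{Reciprocity}

\begin{lemma}\label{lem: relations}
After rescaling the classes $e_v$ and $y_w$, and with suitable constants $m_{ww}$, the following hold in $H^*(G(F))$ for every $v \in \cS$:
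\[
c_v = 0, \qquad e_v = \sum_{w \in \cS^+} m_{vw} y_w .
\]
On any homology class, only finitely many terms of the sum are non-zero.
\end{lemma}

\begin{proof}
We use some standard $K$-theory \cite{We}. For $F' = F$ or $F_v$, there are natural isomorphisms $H_3(\SL(F'), \Z_{(\ell)}) = K_3(F')_{(\ell)}$ and $H_3(\SL(F'), \F_\ell) = K_3(F'; \Z/\ell) = H^1(F', \omega^2)$. Also $K_3(F)_{(\ell)} = 0$, since $F$ is totally real and $\omega^2 \neq 1$. With $2$ inverted, the $\GL_2(F_v)$-coinvariants of $H_2(\SL_2(F_v), \Z)$ and $H_3(\SL_2(F_v), \Z)$ are $K_2(F_v)$ and $K_3^{\mathrm{ind}}(F_v)$; for the latter see \cite[Proposition 6.4]{Mi}. Hence the coinvariants of $H_3(\SL_2(F_v), \F_\ell)$ are $H^1(F_v, \omega^2)$.

The regular representation $G \to \SL_4$ is defined over $F$, and over $F_v$ it is twice the standard one. So the image in $K_3(F_v)$ or $K_3(F_v;\Z/\ell)$ of a homology class of $G(F)$ comes from $F$.

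The folding map $H_3(\SL_2(F_v), \Z) \to H_3(E_v, \Z)$ is invariant, so it factors through $K_3^{\mathrm{ind}}(F_v)$. It therefore vanishes on $H_3(G(F), \Z)$. The class $c_v$ is the reduction of the Bockstein of a character of $H_3(E_v, \Z)$, so $c_v = 0$.

Likewise $e_v$, and $y_v$ for $v \in \cS^+$, are functionals on $H^1(F_v, \omega^2)$. The homology of $K_v^0$ maps to the unramified line, and $e_v$ is non-zero on a finite cyclic subgroup of $K_v^0$. So $e_v$ is non-zero on this line, and $y_v$ vanishes on it.

The functional $y_v$ is not zero. It is the Bockstein followed by the boundary map $H_2(\SL_2(F_v), \Z) \to \Delta_v$. This map is onto because $K_v^0$ and $K_v^1$ are perfect, and it factors through $K_2(F_v)$, which is the sum of $\mu(F_v)$ and a uniquely divisible group. So it is non-zero on the $\ell$-torsion, and $y_v$ is a non-zero multiple of the residue.

A class $z \in H_3(G(F))$ thus gives a global class in $H^1(F, \omega^2)$ equal to $\sum_w y_w(z) \xi_w$, once the $y_w$ are rescaled. Applying $e_v$ to its localization at $v$ gives the second relation.
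\end{proof}

Form the graded algebras
\[
\cA_T := \bigotimes_{v \in T} H^*(A_v) \otimes \bigotimes_{v \in \cS - T} H^*(E_v), \qquad \cP := \cA_\emptyset .
\]
Restriction makes the $\cA_T$ an inverse system, with compatible maps $\cA_T \to H^*(Y_T)$. Let $\cC$ be the free graded-commutative algebra on symbols $\kappa_v$ and $c_v$ for $v \in \cS$. It maps compatibly to the $\cA_T$ by
\[
c_v \mapsto c_v, \qquad \kappa_v \mapsto e_v - \sum_{w \in T \cap \cS^+} m_{vw} y_w ,
\]
and $\cC \to \cP$ is an isomorphism. Eliminating the $e_v$ and using \S\ref{ssec: local classes}, we find
\[
(\cA_T \otimes_\cC \F_\ell) \otimes H^*(D) = R_T .
\]
So Lemmas \ref{lem: null} and \ref{lem: relations} give compatible maps of $\cA_T$-algebras $R_T \to H^*(Y_T)$.

\subsection{Auxiliary primes}
The algebra $\cA_T$ need not be flat over $\cC$. We show that the failure disappears in the inverse system, by adding primes with prescribed linking numbers. Such choices are familiar from the Taylor--Wiles method, and from Labute's work on mild Galois groups \cite{La}.

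\begin{lemma}\label{lem: chebotarev}
Let $T \subset \cS$ be finite and $v \in T$. There is a prime $w \in \cS^+ - T$ such that $m_{vw} \neq 0$, such that $m_{uw} = 0$ for all other $u \in T$, and such that $m_{wu} = 0$ for all $u \in T \cap \cS^+$.
\end{lemma}

\begin{proof}
By Poitou--Tate duality and \eqref{eq: regular}, for each $u \in T$ there is a class $\eta_u \in H^1(F, \omega^{-1})$ which is trivial above $\ell$ and ramified exactly at $u$. Let $w \in \cS^+ - T$. The local invariants of $\xi_w \cup \eta_u$ vanish away from $u$ and $w$, and they sum to zero. So $m_{uw} \neq 0$ if and only if $\eta_u(\Frob_w) \neq 0$.

Restricted to $F(\mu_\ell)$, the $\eta_u$ and the $\xi_u$ become homomorphisms to $\F_\ell$. Each family is linearly independent, and the two lie in different eigenspaces for $\mathrm{Gal}(F(\mu_\ell)/F)$. By Chebotarev's theorem their values on $\Frob_w$ can be prescribed freely.
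\end{proof}

An inverse system is \emph{pro-zero} if each term receives the zero map from some later term.

\begin{prop}\label{prop: flat}
For $i > 0$, the inverse system $\Tor_i^\cC(\cA_T, \F_\ell)$ is pro-zero.
\end{prop}

\begin{proof}
Fix $T$. For each $v \in T$ in turn, choose a prime $w(v)$ by Lemma \ref{lem: chebotarev}, applied to the union of $T$ and the primes already chosen. Let $V$ be the set of these primes and $T' = T \cup V$. In $\cA_{T'}$ we have $\kappa_w = e_w - m_{ww} y_w$ for $w \in V$. For $v \in T$, the element $\kappa_v$ is the sum of an element of $H^*(A_T)$ and a non-zero multiple of $y_{w(v)}$.

Let $\ol\cC$ and $\ol\cA_T$ be the quotients of $\cC$ and $\cA_T$ by the elements $\kappa_w, c_w$ for $w \in V$. Let $\ol\cA_{T'}$ be the quotient of $\cA_{T'}$ by these elements and the $x_w$ for $w \in V$. Thus
\[
\ol\cA_{T'} = H^*(A_T) \otimes {\textstyle\bigwedge}[\,y_w : w \in V\,] \otimes \bigotimes_{u \in \cS - T'} H^*(E_u).
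\]
This is free over $\ol\cC$. Indeed, a triangular change of variables replaces the generators $y_{w(v)}$ by the $\kappa_v$, and the $e_u$ by the $\kappa_u$, and $H^*(A_T)$ is free over the polynomial ring on the $c_v$.

In $\cA_T$ the elements $\kappa_w = e_w$ and $c_w$, for $w \in V$, are free generators. So $\Tor^\cC(\cA_T, \F_\ell) \to \Tor^{\ol\cC}(\ol\cA_T, \F_\ell)$ is an isomorphism. The transition map from $T'$ to $T$ therefore factors through $\Tor_i^{\ol\cC}(\ol\cA_{T'}, \F_\ell)$, which is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm: ring}}
The Eilenberg--Moore spectral sequence of the square in Proposition \ref{prop: square} reads
\[
E_2 = \Tor_r^{H^*(A_T)}\big(H^*(Y_T), H^*(E_T)\big)^j = \Tor_r^{\cA_T}\big(H^*(Y_T), \cP\big)^j \Longrightarrow H^{j-r}(D).
\]
These spectral sequences form an inverse system. To see this for $T \subset T'$, multiply both spaces in the bottom row of the square for $T$ by $E_{T'-T}$. The new square is still cartesian and has the same spectral sequence, and it maps to the square for $T'$.

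Since $\cC \to \cP$ is an isomorphism, we have
\[
(\F_\ell \otimes^{\mathrm{L}}_\cC \cA_T) \otimes^{\mathrm{L}}_{\cA_T} \cP = \F_\ell .
\]
By Proposition \ref{prop: flat}, the system $\Tor_r^{\cA_T}(R_T, \cP)$ is therefore pro-zero in each degree when $r > 0$. Also $R_T \otimes_{\cA_T} \cP$ maps isomorphically to $H^*(D)$, by Lemma \ref{lem: bottom}. So Lemma \ref{lem: nakayama} applies, and $R_T \to H^*(Y_T)$ has pro-zero kernel and cokernel in each degree. All these spaces are finite-dimensional in each degree, so
\[
\varprojlim_T R_T \cong \varprojlim_T H^*(Y_T) = H^*(G(F)). \qed
\]

\appendix

\section{Some homological algebra of towers}\label{app}

We work in the abelian category of inverse systems of vector spaces modulo the pro-zero ones. Graded systems are treated one degree at a time.

\begin{lemma}\label{lem: nakayama}
Let $\cA$ be an inverse system of connected graded-commutative algebras over a field, zero in degree $1$, with compatible surjections onto a fixed connected algebra $\cP$. Let $f \colon R \to M$ be a map of inverse systems of non-negatively graded $\cA$-modules. Write $\Tor_r(-)$ for $\Tor_r^\cA(-, \cP)$. Suppose that:
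\begin{enumerate}
\item $\Tor_r(R)$ is pro-zero for $r > 0$;
\item there is an inverse system of convergent spectral sequences $E_2 = \Tor_r(M)^j \Rightarrow H^{j-r}$, in which $d_s$ lowers $r$ by $s$ and raises $j - r$ by $1$;
\item the composite $\Tor_0(R) \to \Tor_0(M) \to H$ is an isomorphism.
\end{enumerate}
Then the kernel and cokernel of $f$ are pro-zero.
\end{lemma}

\begin{proof}
Let $N$ and $N'$ be the kernel and cokernel, and suppose that both vanish in degrees less than $n$. The augmentation ideal of $\cA$ starts in degree $2$. So the bar complex shows that $\Tor_r(N)$ and $\Tor_r(N')$ vanish in degrees less than $n + 2r$, and that $\Tor_0(N)^n = N^n$ and $\Tor_0(N')^n = (N')^n$.

By (3), the map $\Tor_0(R) \to \Tor_0(\operatorname{im} f)$ is an isomorphism. With (1), this gives $\Tor_r(\operatorname{im} f) = \Tor_{r-1}(N)$ for $r \geq 1$. Now use the long exact sequence for $\operatorname{im} f \to M \to N'$. It shows that
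\[
\Tor_0(M)^n = \Tor_0(R)^n \oplus (N')^n, \qquad N^n \subset \Tor_1(M)^n,
\]
and that for $r \geq 2$ the system $\Tor_r(M)^j$ vanishes when $j - r < n$.

The two displayed terms have total degrees $n$ and $n-1$, so no differential hits them. They have $r \leq 1$, so they support none. They therefore survive to $E_\infty$. But by (3), the whole abutment is accounted for by $\Tor_0(R)$. Hence $N^n$ and $(N')^n$ vanish, and we conclude by induction on $n$.
\end{proof}

\end{document}
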